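# A Deterministic 4/9-Approximation for Submodular Maximization with Linearly Many Queries

Claude

*Autonomous unpublished manuscript*

**Abstract.** A deterministic algorithm is given for maximizing a nonnegative, not necessarily monotone, submodular function on $n$ elements under a cardinality constraint $k$. It has ratio $4/9-\varepsilon$ and makes $O(n\varepsilon^{-2}\log\frac1\varepsilon+k\varepsilon^{-12})$ value queries, which is $O(n)$ for fixed $\varepsilon$. The best previous deterministic ratios were $0.377$ with nearly linearly many queries and $0.401$ with polynomially many. The algorithm interlaces many greedy procedures to shrink the ground set. It then searches the remainder with a deterministic form of a recent inequality of Aggarwal and Lu. The same ratio is obtained under a knapsack constraint with $O_\varepsilon(n)$ queries, where no ratio above $1/4$ was known, even with randomization.

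## 1 Introduction

A function $f:2^N\to\mathbb R_{\ge0}$ on a set $N$ of $n$ elements is *submodular* if the gain from adding an element to a set can only fall as the set grows. Cut functions, coverage functions and many measures of diversity have this property. The problem of maximizing such a function over the sets of at most $k$ elements is denoted MCC. On large inputs, only a few evaluations of $f$ per element are affordable.

For monotone $f$, the problem is well understood. The greedy algorithm has the optimal ratio $1-1/e$ [21, 22], and decreasing thresholds make it run in nearly linear time at a loss of $\varepsilon$ [5].

For non-monotone $f$, speed and determinism have both been costly. Kuhnle [19] obtained ratio $1/4-\varepsilon$ deterministically with $O(\frac n\varepsilon\log\frac k\varepsilon)$ queries by interlacing two greedy procedures. Chen, Nath, Peng and Kuhnle [13] raised the ratio to $0.377-\varepsilon$ with $O_\varepsilon(n\log k)$ queries. Meanwhile, randomized polynomial-time algorithms have reached $4/9$ [2] and then $2\sqrt3-3\approx0.464$ [1]. No algorithm with polynomially many queries achieves $0.4705$ [2].

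### Contributions

The main result is the deterministic algorithm InterlaceSweep (Alg. 3). It has ratio $4/9-\varepsilon$ for MCC and makes $O(n\varepsilon^{-2}\log\frac1\varepsilon+k\varepsilon^{-12})$ queries (Theorems 2 and 3). Relative to [13], the ratio rises from $0.377$ to $0.444$, the factor $\log k$ disappears, and the dependence on $1/\varepsilon$ falls from exponential to polynomial. The ratio also exceeds the best deterministic ratio previously known with any polynomial number of queries (Table 1).

The result extends to a knapsack constraint, with ratio $4/9-\varepsilon$ and $O_\varepsilon(n)$ queries (Theorem 4). This answers the question of Liu and Zhang [20] of whether any linear-query algorithm can exceed $1/4$. It also improves the deterministic polynomial-time ratio $1/e-\varepsilon$ of [10].

The randomized polynomial-time ratio $0.464$ is not reached here. The constants have not been optimized, and no claim is made about practical performance.

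**Table 1: Algorithms for MCC**

| Algorithm | Ratio | Queries | Deterministic? |
|---|---|---|---|
| InterlaceSweep (Alg. 3) | $4/9-\varepsilon$ | $O(n\varepsilon^{-2}\log\frac1\varepsilon+k\varepsilon^{-12})$ | Yes |
| Kuhnle [19] | $1/4-\varepsilon$ | $O(\frac n\varepsilon\log\frac k\varepsilon)$ | Yes |
| Chen and Kuhnle [12] | $1/4-\varepsilon$ | $O_\varepsilon(n)$ | Yes |
| Chen et al. [13] | $0.377-\varepsilon$ | $(1/\varepsilon)^{O(1/\varepsilon)}\,n\log k$ | Yes |
| Chen et al. [13] | $0.385-\varepsilon$ | $(1/\varepsilon)^{O(1/\varepsilon)}\,nk$ | Yes |
| Chen et al. [11] | $0.401$ | polynomial | Yes |
| Buchbinder et al. [9] | $1/e-\varepsilon$ | $O_\varepsilon(n)$ | No |
| Tukan et al. [26] | $0.385-\varepsilon$ | $O_\varepsilon(n+k^2)$ | No |
| Aggarwal and Du [1] | $2\sqrt3-3-\varepsilon$ | polynomial | No |

**Organization.** This section ends with earlier work and notation. Section 2 presents the subroutine Sweep and then InterlaceSweep. Section 3 treats general knapsack constraints.

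### Related Work

The closest work is that of Aggarwal and Lu [2, Lemma 4.1]. For a nonnegative, continuously differentiable DR-submodular function $F$ on the unit cube and a point $p$, they construct a vector $g$ such that
$$F(q)+F(0)\le\tfrac94F\!\left(\tfrac{p}{1+p}\right)+\langle g,q-p\rangle\qquad\text{for all }q.$$
Online gradient ascent [27] then removes the linear term, as in the framework of Pedramfar and Aggarwal [23]. For set functions, $F$ is the multilinear extension, which is evaluated by sampling.

The map $p/(1+p)$, the ordering by $p(1-p)$ and the summation by parts in Section 2.1 are due to Aggarwal and Lu. The hybrid argument goes back to double greedy [8]. The new point in Section 2.1 is that a single set, found deterministically with a constant number of queries per element, satisfies such an inequality within the budget. It is found by applying pipage steps [3] to the error term of the inequality instead of to the objective. Earlier derandomizations maintain a distribution over many sets [6, 7].

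Disjoint greedy solutions were interlaced in [19], and the idea was developed further in [16, 18]. Alaluf et al. [4] keep $O(1/\varepsilon)$ disjoint threshold solutions and run an offline $\alpha$-approximation on their union. This gives ratio $\alpha/(1+\alpha)-\varepsilon$, or about $4/13$ for $\alpha=4/9$. Section 2.2 uses a similar union but avoids this loss: a greedy prefix is fixed as part of the solution, and the term $F(0)$ above pays for the discarded elements.

Section 3 guesses the gains of the most valuable optimal elements and replaces them by cheapest substitutes. This follows Ene and Nguyen [14], who use the idea in place of the partial enumeration of Sviridenko [25] for monotone functions. For further hardness results, see [15, 17].

### Preliminaries

Each element $x$ has a cost $0<c(x)\le k$. A set $S$ is *feasible* if $c(S)=\sum_{x\in S}c(x)\le k$. MCC is the case in which $c\equiv1$ and $k$ is an integer. The largest value of a feasible set is $\mathrm{OPT}$, and $f_x(A)=f(A\cup\{x\})-f(A)$. As in [19], efficiency is measured by the number of queries to $f$.

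Nonnegativity and submodularity give $f(A\cup B)\le f(A)+f(B)$. Also,
$$f(A\cup R)\le f(A)+\sum_{x\in R\setminus A}f_x(A')\qquad\text{whenever }A'\subseteq A.\tag{1}$$
If $P_1,\dots,P_L$ are pairwise disjoint and $O$ is any set, then
$$\max_j f(O\cup P_j)\ge(1-1/L)f(O),\tag{2}$$
because $\sum_j\big(f(O\cup P_j)-f(O)\big)\ge f(O\cup\bigcup_jP_j)-f(O)\ge-f(O)$.

One external result is used.

**Lemma 1** (Pham et al. [24]; see also [20]). *For nonnegative submodular maximization under a knapsack constraint, a deterministic algorithm with $O(n)$ queries computes a number $\Gamma$ with $\mathrm{OPT}\le\Gamma\le19\,\mathrm{OPT}$.*

If $\Gamma=0$, the empty set is optimal, so $\Gamma>0$ is assumed.

Fix an integer $\ell\ge10$ and let $\delta=1/\ell$. An instance is *fine* if it has one of the following types, each with an associated slack $\sigma$.

- **Type I:** $c(x)\le\delta k$ for all $x$. Here $\sigma=\delta k$.
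- **Type II:** $c\equiv1$ and $k<\ell$ is an integer. Here $\sigma=0$.

Every instance of MCC is fine.

## 2 Approximation Algorithms

Section 2.1 gives a procedure that turns a fractional guess of the optimum into a set and a direction in which to improve the guess. Section 2.2 shrinks the instance so that a constant number of such improvements suffices.

### 2.1 The Sweep Algorithm

Sweep (Alg. 1) receives a nonnegative submodular function $h$ on a set $V$, costs $c$, and a vector $p\in[0,1]^V$. Label $V=\{1,\dots,m\}$ so that $\mu_i=p_i(1-p_i)$ is nondecreasing, and let $z_i=p_i/(1+p_i)$.

For $X\subseteq\{1,\dots,i-1\}$, define
$$D_i(X)=h_i(X)+(1-p_i)\,h_i(X\cup\{i+1,\dots,m\}).$$
By submodularity, $D_i$ is nonincreasing in $X$. For $S\subseteq V$, write $S_i=S\cap\{1,\dots,i\}$ and define the potential
$$\Psi_i(S)=\sum_{j=1}^{i}(1+p_j)\big(\mathbf 1[j\in S]-z_j\big)D_j(S_{j-1}).$$
For $y\in[0,1]^V$, let $\Psi_i(y)$ be the expectation of $\Psi_i(S)$ when each $j$ lies in $S$ independently with probability $y_j$. A coordinate is *fractional* if it lies in $(0,1)$.

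> **Algorithm 1: Sweep$(h,c,p)$**
>
> 1. Set $y\gets0$.
> 2. For $i=1,\dots,m$:
>    - Set $y_i\gets z_i$.
>    - If $y_i$ and some $y_u$ with $u<i$ are both fractional, consider the segment of points $y'\in[0,1]^V$ that agree with $y$ outside $\{u,i\}$ and have $\langle c,y'\rangle=\langle c,y\rangle$. Replace $y$ by the endpoint with the larger $\Psi_i$.
> 3. Let $S$ be whichever of $\{i:y_i=1\}$ and $\{i:y_i>0\}$ has the larger $\Psi_m$.
> 4. Let $a_i=h_i(S_{i-1})$ and $b_i=h_i(S_{i-1}\cup\{i+1,\dots,m\})$. Set $g_i\gets b_i$ for $i\in S$ and $g_i\gets a_i$ for $i\notin S$.
> 5. Return $(S,g)$.

The vector $y$ never has more than two fractional coordinates. Every expectation therefore involves at most four sets and is computed exactly.

**Theorem 1.** *Sweep makes $O(m)$ queries. Its output satisfies $c(S)\le\langle c,p\rangle+\max_ic(i)$, and $|S|\le\lceil\sum_ip_i\rceil$ if $c\equiv1$. For every $Q\subseteq V$,*
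$$h(Q)+h(\emptyset)\le\tfrac94h(S)+\langle g,\mathbf 1_Q-p\rangle.\tag{3}$$

*Proof.* The case $m=0$ is trivial, so let $m\ge1$. At an endpoint of the segment in step 2, one of the two moving coordinates is $0$ or $1$. Hence $y$ has at most one fractional coordinate after each iteration. At the end, $\langle c,y\rangle=\langle c,z\rangle\le\langle c,p\rangle$. These two facts give both bounds on the size of $S$.

Before iteration $i$, the vector $y$ has at most two roundings, and their $\Psi_{i-1}$-values are stored. Evaluating $D_i$ on them takes at most eight queries. This determines $\Psi_i$ on these sets with and without $i$, which covers all roundings of both endpoints. Step 4 also takes $O(m)$ queries.

Inequality (3) follows by combining three inequalities:
$$\Psi_m(S)\ge0,\tag{4}$$
$$h(Q)\le h(S)+\langle g,\mathbf 1_Q-\mathbf 1_S\rangle,\tag{5}$$
$$\langle g,p-\mathbf 1_S\rangle+\Psi_m(S)\le\tfrac54h(S)-h(\emptyset).\tag{6}$$

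*Proof of Inequality (4).* It is shown by induction that $\Psi_i(y)\ge0$ after iteration $i$, starting from $\Psi_0=0$.

Once $y_i$ is set to $z_i$, the factor $\mathbf 1[i\in S]-z_i$ has mean zero and is independent of $S_{i-1}$. Since $\Psi_{i-1}$ does not depend on coordinate $i$, it follows that $\Psi_i(y)=\Psi_{i-1}(y)\ge0$ at that moment.

Suppose $y_u$ and $y_i$ are both fractional, and let $X=\{j:y_j=1\}$. As a function of $(y_u,y_i)$, the potential $\Psi_i$ is an affine function plus $\beta y_uy_i$, where
$$\beta=(1+p_i)\big(D_i(X\cup\{u\})-D_i(X)\big)\le0.$$
The segment consists of points $(y_u+\theta/c(u),\,y_i-\theta/c(i))$. Along it, the coefficient of $\theta^2$ is $-\beta/(c(u)c(i))\ge0$. So $\Psi_i$ is convex on the segment, and moving to the better endpoint does not decrease it.

Finally, $\Psi_m(y)$ is a convex combination of the two values compared in step 3. The larger of them is therefore nonnegative.

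*Proof of Inequality (5).* Let $H_i=S_i\cup(Q\cap\{i+1,\dots,m\})$, so that $H_0=Q$ and $H_m=S$. There are three cases for each $i$.

- If $i\in Q\setminus S$, then $h(H_{i-1})-h(H_i)=h_i(H_i)\le a_i=g_i$, since $H_i\supseteq S_{i-1}$.
- If $i\in S\setminus Q$, then $h(H_{i-1})-h(H_i)=-h_i(H_{i-1})\le-b_i=-g_i$, since $H_{i-1}\subseteq S_{i-1}\cup\{i+1,\dots,m\}$.
- Otherwise $H_{i-1}=H_i$.

Summing over $i$ gives (5).

*Proof of Inequality (6).* Note that $D_i(S_{i-1})=a_i+(1-p_i)b_i$, that $(1+p_i)(1-z_i)=1$, and that $(1+p_i)z_i=p_i$. So an element $i\in S$ contributes
$$(p_i-1)b_i+a_i+(1-p_i)b_i=a_i$$
to the left side of (6), and an element $i\notin S$ contributes
$$p_ia_i-p_i\big(a_i+(1-p_i)b_i\big)=-\mu_ib_i.$$

The contributions of the first kind sum to $h(S)-h(\emptyset)$. For the second kind, let $Y_i=S_i\cup\{i+1,\dots,m\}$. The difference $h(Y_i)-h(Y_{i-1})$ equals $-b_i$ if $i\notin S$, and $0$ otherwise. Hence these contributions sum to
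$$\sum_{i=1}^m\mu_i\big(h(Y_i)-h(Y_{i-1})\big)=\mu_mh(S)-\mu_1h(V)-\sum_{i=1}^{m-1}(\mu_{i+1}-\mu_i)h(Y_i)\le\tfrac14h(S).$$
The last step uses $h\ge0$ and $0\le\mu_1\le\dots\le\mu_m\le1/4$. ∎

### 2.2 The InterlaceSweep Algorithm

InterlaceSweep (Alg. 3) receives a fine instance, the integer $\ell$, and a positive number $\Gamma\ge\mathrm{OPT}$. It first calls Interlace (Alg. 2), which grows $\ell$ disjoint sequences under a common decreasing threshold. A sequence $A_j$ is *open* while $c(A_j)<k$.

> **Algorithm 2: Interlace**
>
> 1. Set $A_1,\dots,A_\ell\gets\emptyset$ and $\tau\gets\tau_0=2\ell\Gamma/k$.
> 2. Make one *pass*. For each $x\notin\bigcup_jA_j$ in turn, provided some sequence is open:
>    - Choose an open $A_j$ that maximizes $f_x(A_j)$.
>    - If $f_x(A_j)\ge\tau c(x)$, set $\gamma(x)\gets f_x(A_j)$ and append $x$ to $A_j$.
> 3. If $\tau\le\delta\Gamma/k$, stop. Otherwise set $\tau\gets(1-\delta)\tau$ and go to step 2.

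Let $U=\bigcup_jA_j$, and give each $x\in U$ the positive weight $w(x)=\gamma(x)+\tau_0c(x)$. Let $F_j$ be the prefix of $A_j$ built in the first pass. For $0\le i\le\ell$, let $P_{j,i}$ be the shortest prefix of $A_j$ that contains $F_j$ and has cost at least $i\delta k$. If no such prefix exists, let $P_{j,i}=A_j$.

> **Algorithm 3: InterlaceSweep$(f,c,k,\ell,\Gamma)$**
>
> 1. Run Interlace. Set $T\gets80\ell^9$ and $\eta\gets1/(20\ell^7)$.
> 2. For each $P=P_{j,i}$ with $\kappa:=k-\sigma-c(P)\ge0$:
>    - (a) Set $V\gets U\setminus P$. For each $x\in V$ in turn, delete $x$ from $V$ if $f_x\big((P\cup V)\setminus\{x\}\big)<-2\ell^2w(x)$.
>    - (b) Let $h(X)=f(P\cup X)$ for $X\subseteq V$, let $\mathcal K=\{p\in[0,1]^V:\langle c,p\rangle\le\kappa\}$, and set $p^1\gets0$.
>    - (c) For $t=1,\dots,T$, compute $(S^t,g^t)\gets\text{Sweep}(h,c,p^t)$ and record $P\cup S^t$. Let $p^{t+1}$ be the point of $\mathcal K$ nearest to $\big(p^t_x+\eta g^t_x/w(x)\big)_{x\in V}$ in the norm $\|v\|_w^2=\sum_xw(x)v_x^2$.
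> 3. Return the recorded set $C$ of largest value.

The prefix $P$ stands in for the optimal elements that Interlace discards. It also bounds the remaining marginal gains from above, while step 2(a) bounds them from below. These two bounds make the number of rounds $T$ independent of $n$ and $k$.

**Theorem 2.** *On a fine instance with $\Gamma\ge\mathrm{OPT}$, InterlaceSweep returns a feasible set $C$ with*
$$\tfrac94f(C)\ge\mathrm{OPT}+f(\emptyset)-11\delta\Gamma.\tag{7}$$
*In particular, let $0<\varepsilon<1$, let $\ell=\lceil93/\varepsilon\rceil$, and take $\Gamma$ from Lemma 1. Then on every instance of MCC,*
$$f(C)\ge(4/9-\varepsilon)\,\mathrm{OPT}.$$

*Proof.* By Theorem 1, $c(S^t)\le\kappa+\sigma$. For Type II this uses the fact that $\kappa$ is an integer. So every recorded set is feasible.

It is shown below that there are a prefix $P=P_{j,i}$ and a set $Q\subseteq U\setminus P$ with $c(P)+c(Q)\le k-\sigma$ such that, in the iteration of step 2 for $P$,
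$$f(P\cup Q)+f(P)\ge\mathrm{OPT}+f(\emptyset)-9\delta\Gamma,\tag{8}$$
$$h(Q\cap V)\ge f(P\cup Q)-\delta\Gamma,\tag{9}$$
$$\frac1T\sum_{t=1}^T\langle g^t,\mathbf 1_{Q\cap V}-p^t\rangle\le\delta\Gamma.\tag{10}$$
Apply (3) to $Q\cap V$ and average over $t$. Together with (10), this gives
$$\tfrac94f(C)\ge h(Q\cap V)+f(P)-\delta\Gamma.$$
Inequalities (9) and (8) then yield (7). The statement about MCC follows because $\frac49\cdot11\cdot19<93$.

The proofs of (8)–(10) rely on the following bounds.

**Lemma 2.**

1. *Every $X\subseteq U$ has $f(X)\le2\ell\Gamma$.*
2. *$w(U)\le5\ell^2\Gamma$, and $w(X)\le4\ell\Gamma$ for every feasible $X\subseteq U$.*
3. *$c(F_j)\le\sigma$ for all $j$. In particular, all sequences are open throughout the first pass.*
4. *If $P=P_{j,i}$ and $x\in U\setminus P$, then $f_x(P)\le w(x)$.*

*Proof.* A nonempty $A_j$ is feasible once its last element is removed, and that element is feasible by itself. So $c(A_j)\le2k$, and every subset of $A_j$ has value at most $2\Gamma$. Part 1 follows by subadditivity.

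Next, $\gamma(U)=\sum_j(f(A_j)-f(\emptyset))\le2\ell\Gamma$. Hence $w(X)\le2\ell\Gamma(1+c(X)/k)$ for all $X\subseteq U$. Since $c(U)\le2\ell k$, part 2 follows.

For part 3, $\tau_0c(F_j)\le f(F_j)-f(\emptyset)\le2\Gamma$, so $c(F_j)\le\delta k$. For Type II, $\delta k<1$ forces $F_j=\emptyset$.

For part 4, consider the moment when $x$ is examined in the first pass. At that moment $A_j$ is open and contained in $F_j\subseteq P$. If $x$ is accepted, it joins the sequence where its gain is largest, so $f_x(A_j)\le\gamma(x)$. Otherwise $f_x(A_j)<\tau_0c(x)$. In both cases submodularity gives $f_x(P)\le w(x)$. ∎

*Proof of Inequality (8).* The proof has three steps.

**Step 1: leaving slack.** There is a set $O$ with
$$c(O)\le k-3\sigma,\qquad f(O)\ge\mathrm{OPT}-6\delta\Gamma.\tag{11}$$
To see this, let $O^*$ be optimal. If $c(O^*)\le k-3\sigma$, take $O=O^*$. Otherwise the instance has Type I.

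In that case, order $O^*$ arbitrarily and let $d(x)$ be the gain of $x$ over its predecessors. Then $d(O^*)=\mathrm{OPT}-f(\emptyset)\in[0,\Gamma]$. Delete elements in nondecreasing order of $d(x)/c(x)$ until the deleted cost is at least $3\sigma$. The deleted cost is then at most $4\sigma$, so the deleted elements have total $d$-value at most
$$\frac{4\sigma}{c(O^*)}\,\Gamma\le\frac{4\delta}{1-3\delta}\,\Gamma\le6\delta\Gamma.$$
Each surviving element $x$ gains at least $d(x)$ over its surviving predecessors. So the set $O$ of survivors satisfies (11).

**Step 2: choosing the prefix.** Let $R=O\setminus U$ and $s=c(R)$.

- For Type I, let $i=\lceil s/(\delta k)\rceil$. Then $s\le i\delta k\le s+\sigma$. Also $c(P_{j,i})\le i\delta k+\sigma$, by minimality of the prefix and Lemma 2(3).
- For Type II, let $i=\lfloor s/(\delta k)\rfloor$. Then $s-1<i\delta k\le s$, so $P_{j,i}$ consists of the first $\min\{s,|A_j|\}$ elements of $A_j$.

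In both cases $0\le i\le\ell$, and for every $j$,
$$c(P_{j,i})\le s+2\sigma,\qquad\text{and}\qquad c(P_{j,i})\ge s\ \text{ or }\ P_{j,i}=A_j.$$
The sets $P_{1,i},\dots,P_{\ell,i}$ are disjoint. By (2), one of them, $P=P_{j,i}$, has $f(O\cup P)\ge f(O)-\delta\Gamma$.

Let $Q=(O\cap U)\setminus P$. Then $c(P)+c(Q)\le(s+2\sigma)+(c(O)-s)\le k-\sigma$. By (11) and (1),
$$\mathrm{OPT}-7\delta\Gamma\le f(O\cup P)\le f(P\cup Q)+\sum_{x\in R}f_x(P).$$

**Step 3: paying for the discarded elements.** It remains to show that
$$\sum_{x\in R}f_x(P)\le f(P)-f(\emptyset)+2\delta\Gamma.\tag{12}$$
All accepted gains are positive, so $f(P)\ge f(\emptyset)$. This settles the case $R=\emptyset$. Assume $R\ne\emptyset$, and recall that no element of $R$ is accepted in any pass.

Suppose $c(P)<s$. Then $P=A_j$, and this sequence is open in the last pass. Hence $f_x(P)\le\delta\Gamma c(x)/k$ for all $x\in R$, and the sum in (12) is at most $\delta\Gamma$.

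Suppose instead that $c(P)\ge s$. Let $\tau$ be the threshold at which the last element of $P$ was accepted, so that $f(P)-f(\emptyset)\ge\tau s$. If $\tau<\tau_0$, consider the preceding pass. If $\tau=\tau_0$, consider the first pass, and recall that $F_j\subseteq P$.

Throughout the pass considered, $A_j$ is open and contained in $P$, and the threshold is at most $\tau/(1-\delta)$. So $f_x(P)\le\tau c(x)/(1-\delta)$ for all $x\in R$. Therefore
$$\sum_{x\in R}f_x(P)\le\frac{f(P)-f(\emptyset)}{1-\delta}\le f(P)-f(\emptyset)+2\delta\Gamma,$$
where $f(P)\le\Gamma$ because $P$ is feasible. This proves (12), and hence (8).

*Proof of Inequality (9).* Deleting $x$ in step 2(a) raises $f(P\cup V)$ by more than $2\ell^2w(x)$. By Lemma 2(1), this value stays in $[0,2\ell\Gamma]$. So the deleted elements have total weight at most $\delta\Gamma$. By (1) and Lemma 2(4),
$$f(P\cup Q)\le h(Q\cap V)+w(Q\setminus V)\le h(Q\cap V)+\delta\Gamma.$$

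*Proof of Inequality (10).* Every $x$ that survives step 2(a) passed its test against a superset of the final $V$. By submodularity and Lemma 2(4),
$$-2\ell^2w(x)\le h_x(X)\le w(x)\qquad\text{for all }X\subseteq V\setminus\{x\}.$$
Each $g^t_x$ is such a marginal gain. Hence
$$\sum_x\frac{(g_x^t)^2}{w(x)}\le4\ell^4w(U)\le20\ell^6\Gamma.$$

Let $q=\mathbf 1_{Q\cap V}$. Then $q\in\mathcal K$, and $\|p^1-q\|_w^2\le4\ell\Gamma$ by Lemma 2(2). Projection onto the convex set $\mathcal K$ does not increase the distance to $q$, so
$$\|p^{t+1}-q\|_w^2\le\|p^t-q\|_w^2-2\eta\langle g^t,q-p^t\rangle+20\eta^2\ell^6\Gamma.$$
Summing over $t$ gives
$$\frac1T\sum_{t=1}^T\langle g^t,q-p^t\rangle\le\frac{2\ell\Gamma}{\eta T}+10\eta\ell^6\Gamma=\frac{\delta\Gamma}2+\frac{\delta\Gamma}2.$$
This completes the proof of Theorem 2. ∎

**Theorem 3.** *InterlaceSweep makes $O(n\ell^2\log\ell+\ell^{11}(|U|+1))$ queries. For MCC with the parameters of Theorem 2, the total including the computation of $\Gamma$ is $O(n\varepsilon^{-2}\log\frac1\varepsilon+k\varepsilon^{-12})$.*

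*Proof.* The threshold must fall by a factor of $2\ell^2$, so there are $O(\ell\log\ell)$ passes. Each pass makes $O(\ell n)$ queries.

There are at most $\ell(\ell+1)$ prefixes. Each requires one deletion scan and $T=O(\ell^9)$ rounds. By Theorem 1, the scan and each round take $O(|U|+1)$ queries.

For MCC, every $A_j$ has at most $k$ elements, so $|U|\le\ell k$. ∎

The work other than queries is also small. Each round sorts $V$ and projects onto a box with one linear constraint. Both tasks take $O(|V|\log|V|)$ arithmetic operations.

## 3 Knapsack Constraints

An instance with arbitrary costs is reduced in this section to a constant number of fine instances. The term $f(\emptyset)$ in (7) allows this without loss in the ratio.

Let $r=\ell^2$ and $L=\ell^3$. For a set $G$ and a value $\theta\in\{0,\Gamma/L,2\Gamma/L,\dots,\Gamma\}$, let $\Lambda(G,\theta)$ consist of the $L$ cheapest elements $x\notin G$ with $f_x(G)\ge\theta$. If there are fewer than $L$ such elements, it consists of all of them.

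> **Algorithm 4: KnapsackSweep$(f,c,k,\ell)$**
>
> 1. Compute $\Gamma$ by Lemma 1.
> 2. Generate every set $G$ that can be reached from $\emptyset$ in at most $r$ steps, where a step adds an element of $\Lambda(G',\theta)$ to the current set $G'$, for some $\theta$.
> 3. For each feasible $G$, let $k'=k-c(G)$. Run InterlaceSweep on the function $X\mapsto f(G\cup X)$, with ground set $\{x\notin G:c(x)\le\delta k'\}$, budget $k'$, and the same $\ell$ and $\Gamma$. Record the union of $G$ and the output. If this ground set is empty, record $G$.
> 4. Return the recorded set of largest value.

**Theorem 4.** *Let $0<\varepsilon<4/9$ and $\ell=\lceil119/\varepsilon\rceil$. Under any knapsack constraint, KnapsackSweep returns a feasible set of value at least $(4/9-\varepsilon)\,\mathrm{OPT}$ and makes $(1/\varepsilon)^{O(1/\varepsilon^2)}\,n$ queries.*

*Proof.* Each step offers at most $L(L+1)$ choices, so $\ell^{O(\ell^2)}$ sets are generated. Each of them costs $O(\ell^{11}n)$ queries, by Theorem 3. The instances in step 3 have Type I and optimum at most $\Gamma$. So Theorem 2 applies to them, and all recorded sets are feasible.

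It suffices to find a generated feasible set $G$, and a feasible set $Q$ of its instance in step 3, such that
$$f(G\cup Q)+f(G)\ge\mathrm{OPT}-3\delta\Gamma.\tag{13}$$
Indeed, (7) then shows that the set $C$ recorded for $G$ has $\frac94f(C)\ge\mathrm{OPT}-14\delta\Gamma$. If the ground set is empty, then $Q=\emptyset$ and the same bound is immediate. The ratio follows because $\frac49\cdot14\cdot19<119$.

*Proof of Inequality (13).* Order an optimal set $O=\{o_1,o_2,\dots\}$ greedily: each $o_i$ has the largest gain over $\{o_1,\dots,o_{i-1}\}$ among the remaining elements of $O$. Let $O_1$ consist of the first $\min\{r,|O|\}$ elements. For $x\in O\setminus O_1$, the gain $f_x(O_1)$ is at most each of the first $r$ greedy gains. Hence
$$f_x(O_1)\le\Gamma/r\qquad\text{for all }x\in O\setminus O_1.\tag{14}$$

Start with $G_0=\emptyset$ and process $o_1,\dots,o_{|O_1|}$ in order. If $f_{o_i}(G_{i-1})\le0$, which includes the case $o_i\in G_{i-1}$, let $G_i=G_{i-1}$. Otherwise let $\theta$ be the largest grid value that is at most $f_{o_i}(G_{i-1})$, and form $G_i$ by adding one element of $\Lambda=\Lambda(G_{i-1},\theta)$ as follows.

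- If $o_i\in\Lambda$, add $o_i$. Then $O\cup G_i=O\cup G_{i-1}$.
- If $o_i\notin\Lambda$, then $\Lambda$ has $L$ elements, none costlier than $o_i$. By (2), one of them can be added so that $f(O\cup G_i)\ge(1-1/L)f(O\cup G_{i-1})$.

The final set $G$ is generated in step 2. It satisfies $c(G)\le c(O_1)$ and
$$f(O\cup G)\ge(1-1/L)^r\,\mathrm{OPT}\ge\mathrm{OPT}-\delta\Gamma.\tag{15}$$
In every case, $f(G_i)-f(G_{i-1})\ge\max\{0,\,f_{o_i}(G_{i-1})-\Gamma/L\}$. Summing over $i$ and using submodularity gives
$$\sum_{x\in O_1\setminus G}f_x(G)\le f(G)-f(\emptyset)+r\Gamma/L\le f(G)+\delta\Gamma.\tag{16}$$

Split $O\setminus(O_1\cup G)$ into the set $Q$ of elements of cost at most $\delta k'$ and the set $E$ of the others. Since $c(O\setminus O_1)\le k-c(O_1)\le k'$, the set $Q$ is feasible for the instance of $G$, and $|E|\le\ell$. Two applications of (1), followed by (14) and (16), give
$$f(O\cup G)\le f(G\cup Q)+\sum_{x\in O_1\setminus G}f_x(G)+\sum_{x\in E}f_x(O_1)\le f(G\cup Q)+f(G)+2\delta\Gamma.$$
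Together with (15), this proves (13). ∎
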